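\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Rp}{Re}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\p}{\mathfrak p}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{quest}[thm]{Question}

\begin{document}

\title[Brauer--Siegel theorem for Artin $L$-functions]
{Brauer--Siegel theorem for Artin $L$-functions and algebraic tori}
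\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Brauer--Siegel theorem for Artin $L$-functions which is
uniform in the degree of the character and in the Galois group, and
which depends neither on the Riemann hypothesis nor on Artin's
conjecture. It gives the Tsfasman--Vl\u adu\c t formula for all
asymptotically exact families of Artin characters, and the
Brauer--Siegel theorem for algebraic tori of unbounded dimension.
\end{abstract}

\maketitle

\section{Introduction}

The Brauer--Siegel theorem compares the arithmetic of a number field
with the size of its discriminant. Through the class number formula it
becomes a statement about one analytic quantity, the residue of the
zeta-function, and in this form it makes sense for every Artin
$L$-function.

In its classical version \cite{Br} the theorem says that
$\log(h_KR_K)\sim\log\sqrt{D_K}$ when $K$ runs over normal extensions
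of $\Q$ whose root discriminant tends to infinity. Tsfasman and
Vl\u adu\c t \cite{TV} found the formula that should hold when the
root discriminant is allowed to stay bounded: the limit is then
corrected by an Euler product which records the splitting of small
primes. They proved it under the generalized Riemann hypothesis (GRH)
and for almost normal towers. Further unconditional cases, resting on
Stark's descent of real zeros \cite{St}, are in \cite{Zy}, \cite{Di},
\cite{GLR}.

For general Artin $L$-functions, Duke \cite{Du} bounded the value at
$s=1$ in fixed degree, assuming GRH and Artin's conjecture. Cho, Lemke
Oliver and Zaman \cite{CLZ} obtained effective unconditional bounds,
with constants depending on the Galois group. The corresponding
question on class numbers is the Brauer--Siegel problem for algebraic
tori. It was solved in each fixed dimension by Tsimerman \cite{Ts};
see also Ullmo and Yafaev \cite{UY}.

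Much has changed recently. OpenAI \cite{OA} excluded Landau--Siegel
zeros by an argument with Frobenius congruences. Kerr \cite{Ke}
simplified it, and Banks \cite{Ba} and Kominers (see
\cite[\S1.2]{Ba}) turned it into bounds for Chebotarev sums. Moreover,
two preprints described in \cite[\S1.1]{Ba} assert a common zero-free
half-plane for all Dedekind zeta-functions. Such a half-plane disposes
of the problem for number fields. For an Artin character of degree $d$
it gives, by Brauer induction, an approximating Euler product whose
length is a power of the order of the Galois group. This order can
exceed $d!$, and an uncertainty of size $d\log d$ remains in the
logarithm of the $L$-value. That is too much when the root conductor
is bounded or grows slowly.

Here we remove the dependence on the group altogether. We show that
the leading coefficient of any Artin $L$-function at $s=1$ is
approximated by an Euler product whose length depends only on the root
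conductor (Theorem~\ref{main}). We know of no earlier proof of this,
even under GRH, unless Artin's conjecture is assumed as well. Our proof
does not use the zero-free half-plane. If the half-plane is granted, the
same argument gives bounds of Littlewood's strength
(Theorem~\ref{half}). We deduce the Tsfasman--Vl\u adu\c t formula for
families of Artin characters (Theorem~\ref{family}) and the
Brauer--Siegel theorem for tori of arbitrary dimension
(Theorem~\ref{tori}).

Large primes are treated by the method of \cite{OA}, \cite{Ke},
\cite{Ba}. The main point concerns the primes which are large compared
with the root conductor but too small for any Chebotarev theorem. We do
not look for cancellation among them. We show instead that an
irreducible character of a large group can be large at a Frobenius
element only if this element has many fixed points in a permutation
representation of comparable root conductor. The explicit formula for
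Dedekind zeta-functions shows that such primes are rare. This step uses
the classification of finite simple groups and the character bounds of
\cite{MS} and \cite{LT}.

\section{Main theorem}

For a number field $K$ we denote by $\Gamma_K$ its absolute Galois
group, by $D_K$ the absolute value of its discriminant, and by
$\delta_K$ its root discriminant. Representations of $\Gamma_K$ and
class functions on it always factor through a finite quotient. For an
Artin character $\chi$ of $\Gamma_K$ put
$$
D(\chi)=D_K^{\chi(1)}N\mathfrak f(\chi),\qquad
\delta(\chi)=D(\chi)^{1/([K:\Q]\chi(1))},\qquad
\ell(\chi)=\log 3\delta(\chi).
$$
The conductor $D(\chi)$ and the root conductor $\delta(\chi)$ do not
change under induction. We call $\chi/\chi(1)$ the \emph{normalized}
character. We write $\la F\ra$ for the mean of a class function $F$.
If $\chi$ is a character of $\Gamma_\Q$ and $m=\la\chi\ra$ is the
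multiplicity of the trivial character, we put
$$
L^*(1,\chi)=\lim_{s\to1}(s-1)^mL(s,\chi),
$$
and we denote by $\chi(p^k)$ the trace of the $k$-th power of Frobenius
on the inertia invariants at $p$.

\begin{thm}\label{main}
There are absolute constants $0<c\le1$ and $C>1$ with the following
property. Let $\chi$ be an Artin character of $\Gamma_\Q$ of degree $d$
and root conductor $\delta$, and let $m=\la\chi\ra$. Then for all
$y\ge2$
\begin{equation}\label{euler}
L^*(1,\chi)=\exp(\varepsilon)\prod_{p\le y}\Bigl(1-\frac1p\Bigr)^mL_p(1,\chi),
\qquad
|\varepsilon|\le Cd\Bigl(\frac{\log3\delta}{\log y}\Bigr)^c .
\end{equation}
Moreover, with $d_0=\min_g\Rp\chi(g)\ge-d$,
\begin{equation}\label{bounds}
C^{-d}(\log3\delta)^{d_0-m}\le|L^*(1,\chi)|\le C^d(\log3\delta)^{d-m}.
\end{equation}
\end{thm}

Exponents of this shape occur in \cite{CLZ}. What is new in
\eqref{bounds} is that $C$ is absolute and that only the root conductor
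appears.

The proof takes six steps. All implied constants are absolute, and
$b\in(0,1]$ denotes an absolute constant which may be decreased from
one occurrence to the next.

\medskip
\noindent\emph{Step 1. Conductors and fixed points.}
Let $f$ be the normalized character of a representation $U$ of
$\Gamma_K$ with character $\chi$. For a subgroup $I$, the mean of
$1-\Rp f$ over $I$ is $\codim U^I/\dim U$. By the definition of the
Artin conductor, $\log\delta(\chi)-\log\delta_K$ is a combination of
these numbers, taken over the ramification groups, with non-negative
coefficients independent of $\chi$. Thus for two characters of
$\Gamma_K$ and $B\ge1$,
\begin{equation}\label{mono}
1-\Rp f'\le B(1-\Rp f)\quad\Longrightarrow\quad\ell(\chi')\le B\ell(\chi).
\end{equation}
It is enough that the inequality on the left hold in the mean over
every subgroup.

For a class function $F$ on $\Gamma_K$ and a prime $\p$ of $K$,
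ramified or not, let $F(\p)$ be the mean of $F$ over the Frobenius
coset of the inertia group. Then $(\Ind F)(\p)$ is the sum of
$F(\mathfrak P)$ over the primes $\mathfrak P\mid\p$ of residue degree
one. For $x\ge2$ put
$$
A_K(F)=\frac1{[K:\Q]}\sum_{x<p\le x^2}\frac1p\sum_{N\p=p}F(\p).
$$
This is the integral of $F$ against a positive measure of mass $O(1)$.
Hence $A_K(F^b)\ll A_K(F)^b$ for $F\ge0$. For a finite extension
$K'/K$ we have $A_K(\Ind F)=[K':K]A_{K'}(F)$.

For a finite non-empty $\Gamma_K$-set $\Omega$ let $\varphi(g)$ be the
proportion of points fixed by $g$, and let $\ell(\Omega)$ be the value
of $\ell$ at the permutation character. Note that $\la\varphi\ra$ is
the number of orbits divided by $|\Omega|$.

\begin{lem}\label{basic}
We have
$\displaystyle A_K(\varphi)\ll\frac{\la\varphi\ra}{[K:\Q]}+\frac{\ell(\Omega)}{\log x}$.
\end{lem}

\begin{proof}
Both sides are averages over the orbits, weighted by their sizes. So we
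may assume that $\Omega$ is transitive. It then corresponds to an
extension $K'/K$, and $A_K(\varphi)=A_{K'}(1)$. In the explicit formula
for $\zeta'_{K'}/\zeta_{K'}$ (see \cite{St}) we may discard the zeros
and the gamma factors, by their sign, to get
$$
-\frac{\zeta'_{K'}}{\zeta_{K'}}(\sigma)\le\frac1{\sigma-1}+1+\frac12\log D_{K'}
\qquad(1<\sigma\le3).
$$
With $\sigma=1+1/\log x$ this gives
$\sum_{x<N\p\le x^2}1/N\p\ll1+\log D_{K'}/\log x$. Divide by $[K':\Q]$.
\end{proof}

This is a finite form of the unconditional basic inequality of
\cite{TV}.

\medskip
\noindent\emph{Step 2. Large primes.}
We need a Chebotarev estimate in which the degree enters only through
its logarithm. The congruences, the weights and the averaging over the
Galois group in the proof below come from \cite{OA}, \cite{Ke} and
\cite{Ba}. The dependence on the degree in \cite{Ba} is not sufficient
for us, so we give the details.

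\begin{lem}\label{cheb}
Let $L/\Q$ be a Galois extension, let $E=\log(3[L:\Q]\delta_L)$, and
let $F$ be a class function on $\Gal(L/\Q)$ with $|F|\le1$. For
$z>y\ge2$,
$$
\sum_{y<p\le z}\frac{F(p)-\la F\ra}p\ll\Bigl(\frac E{\log y}\Bigr)^{1/2}.
$$
\end{lem}

\begin{proof}
For $Y>y$, Mertens' theorem gives
\begin{equation}\label{triv}
\sum_{y<p\le Y}\frac1p\ll1+\log\frac{\log Y}{\log y},
\end{equation}
so we may assume $\log y\ge E$. By partial summation it suffices to show
that
$$
\sum_{p\le x}(F(p)-\la F\ra)\frac{\log p}p\ll E+\log\log3x\qquad(x\ge2).
$$
Fix $x$. The root discriminant of a compositum is at most the product
of the root discriminants. Adjoining a root of unity of $2$-power
order, we may therefore assume that $M=[L:\Q]\ge\max(2,\log x)$, at the
cost of adding $O(\log\log3x)$ to $E$. The ramified primes contribute
$O(\log\delta_L)$. It now suffices to prove, for every
conjugation-invariant subset $\mathcal C$ of $G=\Gal(L/\Q)$, that
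\begin{equation}\label{upper}
\sum_{p\le x,\ \mathrm{Frob}_p\subset\mathcal C}\frac{\log p}p
\le\frac rM\log x+O(E),\qquad r=|\mathcal C|,
\end{equation}
the sum being over unramified primes. Indeed, the lower bound follows
on passing to the complement, and the real and imaginary parts of $F$
are integrals of indicator functions. As $\log x\le M$, we may assume
$1\in\mathcal C$. Put
$$
w=M^2,\qquad u=\lceil x\rceil,\qquad T=wu,\qquad N=\lfloor T^{r/M}\rfloor+1 .
$$

We first choose small integers of $L\subset\C$ (cf.\ \cite{BS}). The
successive minima of $\mathcal O_L$ for the norm
$\max_\sigma|\sigma\theta|$ are at least $1$, and by Minkowski's theorem
their product is at most $\delta_L^{M/2}$. Hence the integers of norm
at most $\delta_L$ span a subspace of dimension greater than $M/2$.
Such a subspace is not isotropic for any of the non-degenerate forms
$\mathrm{Tr}(a\theta\theta')$, $a\in L^*$, so products of two of its
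elements span $L$. We obtain a $\Q$-basis
$\omega_1,\dots,\omega_M\in\mathcal O_L$ with all conjugates bounded by
$\delta_L^2$.

Let $\iota\colon L\to\C^r$ be the map
$\theta\mapsto(\sigma\theta)_{\sigma\in\mathcal C}$, and let $\Sigma$
consist of the points $\iota(\sum n_i\omega_i)$ with integers
$0\le n_i<N$. We claim that no non-zero polynomial of degree at most
$T$ vanishes on the $r$-fold sum $\Sigma[r]=\Sigma+\dots+\Sigma$.
Otherwise the zero estimate on $\mathbb G_a^r$ (\cite{Ph};
\cite[Th.~5.1]{Wa}) gives a subspace $H\subset\C^r$ of codimension
$h\ge1$ such that $\Sigma$ has at most $T^h$ classes modulo $H$. Put
$U=\iota^{-1}(H)$. The restrictions $\sigma|_U$, $\sigma\in\mathcal C$,
have rank at most $r-h$ over $L$. By Galois conjugation the same holds
for each translate $\tau\mathcal C$. Choose $\mathcal A\subset G$ with
$|\mathcal A|=\dim_\Q U$ whose restrictions to $U$ are independent.
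Then $|\mathcal A\cap\tau\mathcal C|\le r-h$ for all $\tau$, and
averaging over $\tau$ gives $\dim_\Q U\le M-Mh/r$. Thus $\Sigma$ has at
least $N^{Mh/r}>T^h$ classes modulo $H$. This proves the claim.

Denote the coordinates on $\C^r$ by $Y_\sigma$, and put $X=Y_1$.
Consider the monomials
$$
X^aY^{\mathbf k}=X^a\prod_{\sigma\ne1}Y_\sigma^{k_\sigma},\qquad a+w|\mathbf k|\le T .
$$
Let $J\le(T+1)^M$ be their number, and let $\alpha$ be the mean of $a$
over them. Given $\mathbf k$, the exponent $a$ runs from $0$ to
$wk_1$, where $k_1=u-|\mathbf k|$. By symmetry the unweighted mean of
$k_1$ is $u/r$, and the weights $wk_1+1$ increase with $k_1$. Hence
$\alpha\ge wu/(2r)\ge Mu/2$.

By the claim there are $J$ points of $\Sigma[r]$ at which the matrix of
values of these monomials has non-zero determinant
$\Delta\in\mathcal O_L$. All conjugates of the coordinates are bounded
by $B=MrN\delta_L^2$. So all conjugates of $\Delta$ are bounded by
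$J^JB^{J(\alpha+u)}$.

Let $p\ge w$ be a prime occurring in \eqref{upper}, and let
$\mathfrak P\mid p$ have Frobenius $\sigma\in\mathcal C$. Then
$X^p\equiv Y_\sigma\pmod{\mathfrak P}$ at all our points. Replace each
monomial $X^aY^{\mathbf k}$ by
$$
X^{a-jp}(X^p-Y_\sigma)^jY^{\mathbf k},\qquad j=\lfloor a/p\rfloor .
$$
Since $p\ge w$, this adds to it an integral combination of monomials
from our list which have lower degree in $X$. Thus $\Delta$ is
unchanged, and $v_{\mathfrak P}(\Delta)\ge J(\alpha/p-1)$. This holds
for all $\mathfrak P\mid p$. Taking the norm of $\Delta$ we find
$$
\sum_p\Bigl(\frac\alpha p-1\Bigr)\log p\le\log J+(\alpha+u)\log B .
$$
Divide by $\alpha$. We have $\sum_{p\le x}\log p\ll\alpha$,
$\log J\ll\alpha E$, $u/\alpha\le2/M$, and
$\log B\le(r/M)\log x+O(E)$. The primes $p<w$ contribute $O(E)$. As
$\log x\le M$, we get \eqref{upper}.
\end{proof}

\medskip
\noindent\emph{Step 3. Primitive representations.}
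Let $V$ be a projective representation of $\Gamma_K$ of dimension $e$,
with finite image $P\subset\mathrm{PGL}(V)$. Lift the elements of $P$
to unitary operators and put
$$
t(g)=t_V(g)=\frac{|\tr g|}e,\qquad\kappa(V)=\log|P|,\qquad\ell(V)=\ell(\End V).
$$
Thus $t^2$ is the normalized character of $\End V$. If $V$ is
irreducible, then $\la t^2\ra=1/e^2$ and $e^2\le|P|$.

We call $V$ \emph{primitive} if it is not a direct sum of two or more
non-zero subspaces permuted by $P$. Recall Clifford's description of a
normal subgroup $N\ne1$ of $P$ in this case. The lifts of $N$ span a
$P$-stable semisimple algebra. It is simple, because $P$ permutes its
minimal central idempotents. Hence, as a projective representation,
\begin{equation}\label{cliff}
V=V_1\otimes V_2,\qquad\dim V_1\ge2,
\end{equation}
and the lifts of $N$ span $\End V_1\otimes1$. Any tensor factor $V'$ of
$V$ is primitive and satisfies $t\le t_{V'}$. By \eqref{mono},
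$\ell(V')\le\ell(V)$.

\begin{lem}\label{tail}
Let $V$ be primitive, and put $n=[K:\Q]$, $\kappa=\kappa(V)$,
$\Theta=n+\kappa$. Let $(F,\ell)$ be either $(t,\ell(V))$ or, if $V$ is
a linear representation with character $\psi$, the pair
$(\psi/e,\ell(\psi))$. For $z>y\ge2$,
$$
\frac1n\sum_{y<p\le z}\frac1p\Bigl(\sum_{N\p=p}F(\p)-\la F\ra\Bigr)
\ll\Bigl(\frac{\Theta^3\ell}{\log y}\Bigr)^{1/2}.
$$
\end{lem}

\begin{proof}
Put $U=\End V$ in the first case and $U=V$ in the second. Let
$H=\Gal(L_1/K)$ be the image of $\Gamma_K$ in $\mathrm{GL}(U)$, and let
$Z$ be its subgroup of scalars. Then $H/Z=P$, and $Z=1$ in the first
case.

Let $I\ne1$ be a subgroup of $H$. If $I\subset Z$, then $U^I=0$.
Otherwise the images of at most $\log_2|P|$ conjugates of $I$ generate
a normal subgroup $N\ne1$ of $P$. By \eqref{cliff}, the common fixed
space of these conjugates is $1\otimes\End V_2$ in the first case and
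$0$ in the second. Its dimension is at most $\frac14\dim U$. So in all
cases $\codim U^I\ge\dim U/(1+2\kappa)$. Applying \eqref{mono} to the
regular character of $H$, we get
\begin{equation}\label{rd}
\log3\delta_{L_1}\le(1+2\kappa)\ell .
\end{equation}
At least half of the regular representation is non-invariant under any
$I\ne1$. Hence \eqref{mono} also gives, for every one-dimensional
character $\xi$ of a subgroup of $H$,
\begin{equation}\label{lin}
\ell(\xi)\le2\log3\delta_{L_1}\ll(1+\kappa)\ell .
\end{equation}

In the second case take $\xi=\det\psi$. Then $|Z|$ is at most $e$ times
the order of $\xi$. By Minkowski's bound,
$h_K\le D_K\zeta_K(2)\le2^nD_K$. By class field theory the order of
$\xi$ is therefore at most $2^nh_KN\mathfrak f(\xi)\le4^nD(\xi)$. Thus
$\log|H|\ll n(1+\kappa)\ell$ in both cases.

The normal closure $L$ of $L_1$ over $\Q$ is a compositum of at most
$n$ conjugates of $L_1$. So $[L:\Q]\le(n|H|)^n$ and
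$\delta_L\le\delta_{L_1}^n$, whence
$E\ll n^2(1+\kappa)\ell\le\Theta^3\ell$. Apply Lemma~\ref{cheb} to
$\frac1n\Ind_K^\Q F$.
\end{proof}

\medskip
\noindent\emph{Step 4. Character values and fixed points.}
The next lemma is purely group-theoretic.

\begin{lem}\label{group}
Let $P\subset\mathrm{PGL}(V)$ be a finite group with a minimal normal
subgroup $S$ which is irreducible on $V$ and is either abelian or
simple. Put $\kappa=\log|P|$. There is a finite $P$-set $\Omega$ whose
fixed point proportion $\varphi$ satisfies
$$
\textup{(a) }1-\varphi\ll1-t^2,\qquad
\textup{(b) }t\ll\varphi^b+\kappa^{-b},\qquad
\textup{(c) }\la\varphi\ra\ll\kappa^{-b}.
$$
\end{lem}

\begin{proof}
If $|P|$ is bounded, take a single point. So let $|P|$ be large. Note
that (a) holds for every $\Omega$ if $t$ is bounded away from $1$ on
$P\setminus\{1\}$.

\emph{The abelian case.} Let $S\cong\F_r^n$ with $r$ prime. Commutators
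of lifts define a pairing $S\times S\to\C^*$, which is non-degenerate
by Schur's lemma. It follows that $t=0$ on $S\setminus\{1\}$, that the
lifts of $S$ form a basis of $\End V$, and that $S$ is its own
centralizer in $P$. In particular $\kappa\le(n^2+n)\log r$. An element
$g$ permutes the lines of this basis, so
$$
t(g)^2\le|C_S(g)|/|S| .
$$
Thus $t(g)^2\le1/r$ for all $g\ne1$, and (a) is automatic. If $r\ge n$,
then $\kappa\ll r^3$, and the regular action $\Omega=P$ satisfies (b)
and (c). If $r<n$, then $\kappa\ll n^3$, and we let $P$ act on
$\Omega=S$ by conjugation. Then $t^2\le\varphi$. By minimality every
non-trivial orbit spans $S$, so $\la\varphi\ra\le1/n+r^{-n}$.

Now let $S$ be non-abelian simple. An element centralizing $S$ commutes
with its lifts, since $S$ is perfect, and so is trivial. Hence
$S\subset P\subset\Aut S$ and $|S|$ is large. By the classification,
$S$ is alternating or of Lie type.

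\emph{Alternating groups.} Here $P=\mathrm A_n$ or $\mathrm S_n$, and
$\kappa\le n^2$. Take $\Omega=\{1,\dots,n\}$, so that (c) holds. Put
$\varphi^+=\max(\varphi,1/n)$. By \cite[Th.~1]{MS}, for large $n$ every
irreducible character $\lambda$ of $\mathrm S_n$ satisfies
$$
|\lambda(g)|\le\lambda(1)^{1+b\log\varphi^+(g)/\log n}.
$$
Non-linear characters have degree at least $n-1$, so for them
$|\lambda|/\lambda(1)\le(\varphi^+)^b$.

Let $f$ be the normalized character of $\End V$, induced to
$\mathrm S_n$ if $P=\mathrm A_n$. The $\mathrm A_n$-invariants make up
the fraction $1/e^2$ of this representation, and $e^2\ge n$ because
$\End V$ contains a non-trivial representation of $\mathrm A_n$. Hence
$$
f\le e^{-2}+(1-e^{-2})(\varphi^+)^b .
$$
On $P$ we always have $t^2\le2f$, which gives (b). If $g$ has at most
one fixed point, it also gives $t(g)^2\le1/2$. If $g$ has two fixed
points, it commutes with a transposition, so $t(g)^2=f(g)$ and
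$$
1-t(g)^2\ge\tfrac34\bigl(1-\varphi(g)^b\bigr)\ge\tfrac34b\,(1-\varphi(g)).
$$
This proves (a).

\emph{Groups of Lie type.} Let $S$ have rank $\rho$ over $\F_q$. Then
$\kappa\ll\rho^2\log q$. By \cite{LS}, every non-trivial projective
representation of $S$ has dimension at least $q^{b\rho}$. Hence every
proper subgroup has index at least $q^{b\rho}$. Larsen and Tiep
\cite[Th.~A]{LT} prove that
$$
|\lambda(h)|/\lambda(1)\le\lambda(1)^{-b\log|h^G|/\log|G|}
$$
for all irreducible characters $\lambda$ of all quasisimple groups $G$
of Lie type. For a classical group in dimension $n$, the quotient
$\log|h^G|/\log|G|$ may be replaced by $s(h)/n$ \cite[\S\S5--6]{LT}.
Here $s(h)$ is the codimension of the largest eigenspace of a lift of
$h$ to the natural module over $\overline{\F}_q$. Thus for
$1\ne h\in S$,
\begin{equation}\label{LT}
t(h)\le q^{-b},\qquad\text{and}\quad t(h)\le q^{-bs(h)}\ \text{ if $S$ is classical.}
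\end{equation}

To pass from $S$ to $P$, write $[g,h]=g^{-1}hgh^{-1}\in S$ for $g\in P$,
$h\in S$. By Schur's lemma the mean of the operators $hgh^{-1}$ over
$h\in S$ is the scalar $\tr g/e$. Multiplying by $g^{-1}$ and taking
the trace, we get
\begin{equation}\label{comm}
t(g)^2\le\frac1{|S|}\sum_{h\in S}t([g,h]).
\end{equation}
If $g\ne1$, then $\mu=[S:C_S(g)]\ge\max(2,q^b)$, and \eqref{LT} gives
$t(g)^2\le\mu^{-1}+(1-\mu^{-1})q^{-b}$. So $t(g)$ is bounded away from
$1$, and $t(g)\ll q^{-b}$. In particular (a) is automatic. If
$\rho\le q$ or $\rho$ is bounded, then $\kappa\ll q^3$ and we take
$\Omega=P$.

Otherwise $S$ is classical of large dimension $n$, and
$\kappa\ll n^3$. For $S=\mathrm{PSL}_n(q)$ let $\Omega$ be the disjoint
union of the points and the hyperplanes of the projective space. In the
other cases let $\Omega$ be the set of singular points. We use the
following standard facts \cite[Ch.~2]{KL}. The group $\Aut S$ acts on
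$\Omega$, and $S$ has at most two orbits. For $\omega\in\Omega$, the
orbits of the stabilizer $S_\omega$ on $\Omega\setminus\{\omega\}$ are
determined by type and by incidence or orthogonality, and each has at
least $2^{n/4}$ elements. This gives (c).

Let $h\in S$ have $1\le s=s(h)\le n/4$. Its largest eigenspace $W$ is
defined over the field of the natural module, which has $q$ or $q^2$
elements. The singular vectors are the zeros of a quadratic form over
$\F_q$, possibly the zero form. By Warning's theorem
\cite[Th.~6.11]{LN}, $W$ contains at least $|W|/q^2$ of them. Hence
$\varphi(h)\ge\frac12q^{-2s-2}\ge q^{-5s}$. For $\mathrm{PSL}_n$ we
apply this to the module and to its dual. By \eqref{LT} we obtain
$$
t(h)\le\varphi(h)^b+2^{-bn}\qquad\text{for all }h\in S.
$$

Finally, $[g,h]$ fixes $\omega$ if and only if
$hgh^{-1}\omega=g\omega$. Replacing $h$ by $zh$ with $z\in S_\omega$,
we see that the proportion of $h\in S$ with this property is at most
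$1/|S_\omega g\omega|$. This is at most $2^{-n/4}$ unless
$g\omega=\omega$. So the mean of $\varphi([g,h])$ over $h$ is at most
$\varphi(g)+2^{-n/4}$. By \eqref{comm} and concavity,
$$
t(g)^2\le\bigl(\varphi(g)+2^{-n/4}\bigr)^b+2^{-bn},
$$
which proves (b).
\end{proof}

\medskip
\noindent\emph{Step 5. Intermediate primes.}

\begin{prop}\label{rare}
Let $V$ be a primitive projective representation of $\Gamma_K$ of
dimension at least $2$. For all $x\ge2$,
$$
A_K(t_V)\ll\eta^b,\qquad\text{where }\ \eta=\frac1{\kappa(V)}+\frac{\ell(V)}{\log x}.
$$
\end{prop}

\begin{proof}
We may assume $\eta<1$. Write $\kappa=\kappa(V)$, so that
$\kappa\ge1/\eta$.

(i) Suppose that $P$ is as in Lemma~\ref{group}; primitivity is not
needed here. By (a) and \eqref{mono}, $\ell(\Omega)\ll\ell(V)$. By (c)
and Lemma~\ref{basic}, $A_K(\varphi)\ll\eta^b$. By (b),
$A_K(t)\ll\eta^{b_1}$ with an absolute constant $b_1\in(0,1]$.

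(ii) Suppose that $P$ has an irreducible minimal normal subgroup
$S_1\times\dots\times S_k$, where $k\ge2$ and the $S_i$ are non-abelian
simple. As the $S_i$ are perfect, their lifts span commuting algebras.
These generate $\End V$ and so have trivial centres. Thus
$V=W_1\otimes\dots\otimes W_k$, and $P$ permutes the algebras
$\End W_i$ transitively. Put $w=\dim W_i\ge2$.

The trace of $g$ on $\End V$ is a product over the cycles of this
permutation, and each factor lies in $[0,w^2]$. If $g$ moves $j$
indices, it follows that
\begin{equation}\label{wreath}
t(g)\le w^{-j/2}\prod_{i\text{ fixed}}t_{W_i}(g).
\end{equation}
In particular $1\le\frac43(1-t(g)^2)$ if $j\ne0$.

Take first $\Omega=\{1,\dots,k\}$. By \eqref{wreath} we have
$1-\varphi\le\frac43(1-t^2)$ and $t\le2\varphi+2^{-k/4}$. So
\eqref{mono} and Lemma~\ref{basic} give $A_K(t)\ll1/k+\eta$. This is
enough if $k\ge\eta^{-b_1/4}$.

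Now let $k<\eta^{-b_1/4}\le\kappa^{1/4}$. The stabilizer of the first
index defines an extension $K_1/K$ of degree $k$, and $W=W_1$ is a
projective representation of $\Gamma_{K_1}$. Its image lies between
$S_1$ and $\Aut S_1$, so (i) applies to it. The normalized character of
$\Ind\End W$ is $\frac1k\sum_{i\text{ fixed}}t_{W_i}^2$. Hence
$\ell(W)\le\frac43\ell(V)$ by \eqref{wreath} and \eqref{mono}.

We have $\kappa\le k\log k+k\,\kappa(W)$, so
$\kappa(W)\gg\kappa^{1/2}$. The image in $\mathrm{PGL}(W)$ has no
non-trivial abelian normal subgroup. So Jordan's theorem with Schur's
bound $(\sqrt{8w}+1)^{2w^2}$ \cite[\S36]{CR} gives
$\kappa(W)\ll w^3$. By \eqref{wreath}, $t\le\Ind t_W+1/w$. Therefore
$$
A_K(t)\ll kA_{K_1}(t_W)+\frac1w\ll k\eta^{b_1/2}+\eta^{1/6}\ll\eta^b .
$$

(iii) In general, repeated use of \eqref{cliff} gives
$V=V_1\otimes\dots\otimes V_s$, where $\dim V_i\ge2$ and every
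non-trivial normal subgroup of the image in $\mathrm{PGL}(V_i)$ is
irreducible. So (i) or (ii) applies to each $V_i$. Also
$\kappa\le\sum\kappa(V_i)$. Put $z=\eta^{-1/10}$.

If $[K:\Q]\ge z$, Lemma~\ref{basic} for a single point gives
$A_K(t)\le A_K(1)\ll1/z+\eta$. If $\kappa(V_i)\ge z$ for some $i$, then
$A_K(t)\le A_K(t_{V_i})\ll(1/z+\eta)^b$.

In the remaining case $s>\kappa/z\ge z^9$. Let $V'$ be the product of
the first $\lceil\log_2z\rceil$ factors. Then $\dim V'\ge z$ and
$[K:\Q]+\kappa(V')\ll z^2$. Moreover
$\la t_{V'}\ra\le\la t_{V'}^2\ra^{1/2}\le1/z$. By Lemma~\ref{tail},
$$
A_K(t)\le A_K(t_{V'})\ll\frac1z+(z^6\eta)^{1/2}\ll\eta^{1/10}.\qedhere
$$
\end{proof}

\medskip
\noindent\emph{Step 6. End of the proof of Theorem~\ref{main}.}
Put $\ell=\ell(\chi)$. We show that
\begin{equation}\label{key}
\sum_{y<p\le z}\frac{\chi(p)-m}p\ll d\Bigl(\frac\ell{\log y}\Bigr)^c
\qquad(z>y\ge2).
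\end{equation}
If $\chi=\sum\chi_i$, then $d\ell=\sum\chi_i(1)\ell(\chi_i)$. By
concavity we may assume that $\chi$ is irreducible and non-trivial. By
\eqref{triv} we may assume that $\log y\ge\ell$.

Write $\chi=\Ind_K^\Q\psi$, where $\psi$ is the character of a
primitive linear representation $V$, possibly one-dimensional. Then
$\la\psi\ra=0$ and $\ell(\psi)=\ell$. Since
$1-t^2\le2(1-\Rp\psi/e)$, we have $\ell(V)\le2\ell$. Put
$\Theta=[K:\Q]+\kappa(V)$. For all $x\ge2$,
$$
\frac1d\sum_{x<p\le x^2}\frac{|\chi(p)|}p\le A_K(t)
\ll\Bigl(\frac1\Theta+\frac\ell{\log x}\Bigr)^b .
$$
This follows from Lemma~\ref{basic} if $[K:\Q]\ge\Theta/2$, and from
Proposition~\ref{rare} otherwise.

Put $x_j=y^{2^j}$, and let $J\ge0$ be the least index with
$\log x_J>\Theta^6\ell$. For $j<J$ we have
$1/\Theta\le(\ell/\log x_j)^{1/6}$. So the primes in $(y,x_J]$
contribute to \eqref{key} at most a constant times
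$$
d\sum_{j\ge0}\Bigl(\frac\ell{2^j\log y}\Bigr)^{b/6}\ll d\Bigl(\frac\ell{\log y}\Bigr)^{b/6}.
$$
By Lemma~\ref{tail}, the primes in $(x_J,z]$ contribute
$$
\ll d\Bigl(\frac{\Theta^3\ell}{\log x_J}\Bigr)^{1/2}
\le d\Bigl(\frac\ell{\log y}\Bigr)^{1/4}.
$$
This proves \eqref{key}.

For $s>1$ we have
$$
L(s,\chi)\zeta(s)^{-m}=\exp\sum_p\sum_{k\ge1}\frac{\chi(p^k)-m}{kp^{ks}} .
$$
By \eqref{key} the series converges at $s=1$, and by Abel's theorem the
exponential of its sum is $L^*(1,\chi)$. The terms with $p>y$, $k\ge2$
contribute $O(d/y)$. This proves \eqref{euler}. For \eqref{bounds},
take $y=3\delta$ and use $d_0\le\Rp\chi(p)\le d$ and Mertens' theorem.
\qed

\medskip

A zero-free half-plane shortens the Euler product. The hypothesis of the
next theorem follows from GRH. It is also asserted by the preprints
mentioned in the introduction, which we have not checked.

\begin{thm}\label{half}
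Suppose that for some $\theta<1$ no Dedekind zeta-function vanishes in
the half-plane $\Rp s>\theta$. Then Theorem~\ref{main} holds with
$\log3\delta$ replaced by $\log(3\log3\delta)$ and with constants
depending only on $\theta$.
\end{thm}

\begin{proof}
All constants may now depend on $\theta$. Put $\ell^*=\log3\ell>1$.
This is a concave function of $\ell$, and $\ell'\le B\ell$ implies
$\ell'^*\le B\ell^*$ for $B\ge1$. So Steps 5 and 6 apply with $\ell^*$
in place of $\ell$, once Lemmas~\ref{basic} and~\ref{tail} are proved
in this form. For \eqref{bounds} one takes $y=3\ell$.

Let $\xi$ be a one-dimensional character of $\Gamma_{K'}$. Its Hecke
$L$-function is a factor of the zeta-function of an abelian extension
of $K'$, and so has no zeros for $\Rp s>\theta$. Since
$[K':\Q]\ll\log3D(\xi)$, the usual explicit formula
\cite[Ch.~5]{IK} gives
\begin{equation}\label{hecke}
\sum_{y<p\le z}\frac{(\Ind_{K'}^\Q\xi)(p)-\la\xi\ra}p\ll y^{-b}\log3D(\xi).
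\end{equation}
For $\xi=1$ and $\ell=\log3\delta_{K'}$ we get
$A_{K'}(1)\ll[K':\Q]^{-1}+x^{-b}\ell$. If $\log x\ge2\ell^*/b$, the last
term is $O(1/\log x)$. For smaller $x$ we use $A_{K'}(1)\ll1$. This
gives Lemma~\ref{basic} with $\ell^*$ for transitive sets, and by
concavity for all sets.

Now take the notation of Lemma~\ref{tail} and its proof. We have
$F(gz)=F(g)\omega(z)$ for $z\in Z$, where $\omega$ is a character of
$Z$. For each coset $gZ$ let $H_g$ be the abelian group generated by
$g$ and $Z$. Let $F_g$ be the function on $H_g$ equal to $F$ on $gZ$
and to $0$ elsewhere. It is a combination of the characters of $H_g$
extending $\omega$, and the absolute values of the coefficients add up
to $|F(g)|\le1$. The formula for induced functions gives
$$
F=\sum_{gZ\in P}\frac1{[H:H_g]}\Ind_{H_g}^HF_g .
$$
By \eqref{lin}, each character $\xi$ occurring in $F_g$ satisfies
$\log3D(\xi)\ll n[H:H_g](1+\kappa)\ell$. By \eqref{hecke}, the left-hand
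side in Lemma~\ref{tail} is therefore
$$
\ll y^{-b}|P|(1+\kappa)\ell\ll y^{-b}\exp(2\kappa+\ell^*).
$$
This is $O(y^{-b/2})$ as soon as $\log y\ge2(2\kappa+\ell^*)/b$. Smaller
primes are covered by \eqref{triv}. We obtain Lemma~\ref{tail} with
$\ell^*$.
\end{proof}

Up to the value of $C$, the bounds \eqref{bounds} in this form cannot
be improved in general. To see this, take multiples of the quadratic
characters with extreme values of $L(1,\chi)$ found by Chowla
\cite{Ch}.

\medskip

We return to unconditional statements. Let $\chi_i$ be Artin characters
of $\Gamma_\Q$ of degrees $d_i$. Following \cite{TV}, put
$g_i=\log\sqrt{D(\chi_i)}$. Call the family \emph{asymptotically exact}
if $g_i\to\infty$, the ratio $d_i/g_i$ is bounded, and the limits
$$
\beta_0=\lim_{i\to\infty}\frac{\la\chi_i\ra}{g_i},\qquad
\beta_{p^k}=\lim_{i\to\infty}\frac{\chi_i(p^k)}{g_i}
$$
exist for all prime powers. Every family satisfying the first two
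conditions has an asymptotically exact subfamily.

\begin{thm}\label{family}
For every asymptotically exact family of Artin characters,
$$
\lim_{i\to\infty}\frac{\log|L^*(1,\chi_i)|}{g_i}
=\sum_p\sum_{k\ge1}\frac{\Rp\beta_{p^k}-\beta_0}{kp^k},
$$
and the series over the primes, taken in increasing order, converges.
In particular the limit is $0$ if $\delta(\chi_i)\to\infty$.
\end{thm}

\begin{proof}
The ratio $d_i\ell(\chi_i)/g_i=2+(d_i/g_i)\log3$ is bounded, and
$\ell^c\le\ell$. Hence the error in \eqref{euler}, divided by $g_i$, is
at most a constant times $(\log y)^{-c}$, uniformly in $i$. For fixed
$y$ the logarithm of the absolute value of the finite product, divided
by $g_i$, tends to the part $p\le y$ of the series. Let $i\to\infty$
and then $y\to\infty$. If $\delta(\chi_i)\to\infty$, then
$d_i/g_i\to0$ and all the $\beta$'s vanish.
\end{proof}

For the permutation characters of number fields $K_i$, the ratio
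$d_i/g_i$ is bounded by Minkowski's theorem. The class number formula
then turns Theorem~\ref{family} into the formula conjectured in
\cite{TV},
$$
\lim_{i\to\infty}\frac{\log(h_{K_i}R_{K_i})}{g_i}
=1+\sum_q\phi_q\log\frac q{q-1}-\phi_{\mathbb R}\log2-\phi_\C\log2\pi ,
$$
for all asymptotically exact families of fields. Here $\phi_q$,
$\phi_{\mathbb R}$, $\phi_\C$ are the limits of the numbers of places of
each type divided by $g_i$.

\medskip

Let now $T$ be a torus over $\Q$. Let $X$ be its character lattice and
$\chi$ the character of $X\otimes\C$. Denote by $h_T$ and $R_T$ its
class number and regulator, normalized as in \cite{Sh} and
\cite[\S2.1]{UY}, and by $\Sha(T)$ its Shafarevich--Tate group.

\begin{thm}\label{tori}
Let $T$ have dimension $d\ge1$, conductor $D=D(\chi)$ and root
conductor $\delta=D^{1/d}$. Then
$$
\log\bigl(|\Sha(T)|\,h_TR_T\bigr)=\log\sqrt D
+O\Bigl(\frac{d\log3\delta}{\log(3\log3\delta)}\Bigr)
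$$
with an absolute implied constant. In particular,
$$
\frac{\log\bigl(|\Sha(T)|\,h_TR_T\bigr)}{\log\sqrt D}\longrightarrow1
$$
in every family of tori with $\delta\to\infty$, whatever the dimensions.
\end{thm}

\begin{proof}
Combine Shyr's class number formula \cite{Sh}, Ono's formula for the
Tamagawa number \cite{On}, and the formula for the quasi-discriminant
in \cite[Prop.~3.1]{UY}. They give
$$
|\Sha(T)|\,h_TR_T=
\frac{w_T\,|H^1(\Gamma_\Q,X)|}{\gamma_T\prod_p|\Phi_p(\F_p)|}\,L^*(1,\chi)\sqrt D .
$$
Here $w_T$ is the number of torsion units, and the archimedean factor
satisfies $1\le\gamma_T\le(2\pi)^d$. The group $\Phi_p$ is the component
group of the N\'eron model $\mathcal T$ of finite type at $p$. Its order
is $|H^1(I_p,X)|$, where $I_p$ is the inertia group \cite{Xa}.

We claim that for a lattice $X$ acted on by a finite group $G$,
\begin{equation}\label{H1}
|H^1(G,X)|\le2^{\rk X/X^G}.
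\end{equation}
The group $H^1(G,X)$ embeds in $H^1(G,X/X^G)$, so we may assume
$X^G=0$. Then $H^1(G,X)=X'/X$, where $X'$ is the lattice of vectors of
$X\otimes\Q$ which are invariant modulo $X$. Consider the open Voronoi
cell of $X$ for an invariant Euclidean norm. It is $G$-stable, and no
two of its points are congruent modulo $X$. Any point of $X'$ in it is
therefore invariant, and hence zero. Minkowski's convex body theorem
gives $[X':X]\le2^{\rk X}$, as claimed.

Thus $|H^1(\Gamma_\Q,X)|\le2^d$, and $|\Phi_p|\le2^{a_p}$ with
$a_p=\rk X/X^{I_p}\le\min(d,v_p(D))$. The group $\mathcal T(\Z_p)$ has a
pro-$p$ subgroup of index at most $2^d(p+1)^d$. Using $p=2$ and $p=3$
we get $w_T\le48^d$. Finally, with $\ell=\log3\delta$ and
$z=2\sqrt\ell$,
$$
\sum_pa_p\le dz+\frac{\log D}{\log z}\ll\frac{d\ell}{\log3\ell}.
$$
By \eqref{bounds}, $|\log L^*(1,\chi)|\ll d\log3\ell$. The theorem
follows.
\end{proof}

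\section{Generalizations}

The restriction to the ground field $\Q$ is only apparent. By
induction, Theorem~\ref{main} applies with the same constants to a
character $\chi$ of any number field $K$, with $d=[K:\Q]\chi(1)$.
Likewise Theorem~\ref{tori} applies to Weil restrictions of tori over
varying number fields.

We have not tried to optimize the exponent $c$. The value $c=1$ would
follow, by partial summation, from the next statement, which we cannot
prove unconditionally.

\begin{conj}\label{conj}
For every Artin character $\chi$ of $\Gamma_\Q$ of degree $d$ and root
conductor $\delta$, and all $x\ge2$,
$$
\sum_{p\le x}(\chi(p)-\la\chi\ra)\frac{\log p}p\ll d\log3\delta
$$
with an absolute implied constant.
\end{conj}

\begin{remark}
Conjecture~\ref{conj} follows from Artin's conjecture together with the
hypothesis of Theorem~\ref{half}. Our method does not reach it, because
Step~5 discards the signs of the character values.
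\end{remark}

We end with two questions.

\begin{quest}
The bound of Step~5 is unaffected by a twist by $p^{-i\tau}$, but
Step~2 is algebraic and does not allow such twists. Does
Theorem~\ref{main} hold unconditionally on the whole line $\Rp s=1$,
with $\delta$ replaced by $\delta(1+|\tau|)$?
\end{quest}

\begin{quest}
Can Proposition~\ref{rare} be proved without the classification of
finite simple groups? Is there an analogue for compatible systems of
Galois representations with infinite image?
\end{quest}

\end{document}
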